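\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\III{\operatorname{III}}
\def\II{\operatorname{II}}
\def\Ad{\operatorname{Ad}}
\def\Aut{\operatorname{Aut}}
\def\id{\operatorname{id}}
\def\fl{\operatorname{fl}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\begin{document}

\title{Prime Factors that Split after Tensoring with a Powers Factor.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $c\in 8\mathbb{N}$ we construct a full prime type III factor $P$ whose tensor product with the Powers factor $R_\mu$ is a tensor product of two nonamenable factors exactly when $\mu=\exp(-\pi\sqrt{c/(6k)})$ for some positive integer $k$. We also show that prime factorization of full type III$_\lambda$ factors is not unique whenever $(\log\lambda)^2/\pi^2$ is rational.
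\end{abstract}
\maketitle

\section{Introduction.}

A diffuse factor is \emph{prime} if each of its decompositions $C\otimes D$ has a type I member. A nonamenable factor is \emph{semi-prime} if each such decomposition has an amenable member \cite{IM}. The first separable prime factors came from free entropy: Ge \cite{Ge} and Stefan \cite{St} treated type II$_1$, and Shlyakhtenko \cite{Sh} treated type III$_\lambda$. Ozawa and Popa \cite{OP} began the study of unique prime factorization, which was carried over to type III in \cite{HI,HMV}. For an arbitrary full factor, Isono and Marrakchi \cite{IM} proved that there are only countably many tensor decompositions up to stable unitary conjugacy, and they found full factors with no prime factorization at all.

By spectral gap \cite{Po}, a full factor $P$ can be recovered up to stable isomorphism from its tensor product with the hyperfinite II$_1$ factor $R$. This suggests that tensoring a full prime factor with an amenable one should always give a semi-prime factor. We show that this is false, and that the outcome depends arithmetically on the type of the amenable factor. For $c\in8\mathbb{N}$ put
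\[
\Sigma_c=\bigl\{\exp\bigl(-\pi\sqrt{c/(6k)}\,\bigr):k=1,2,\dots\bigr\}.
\]
For every $\lambda\in\Sigma_c$ we construct a full prime factor $P$ of type III$_\lambda$ such that $P\otimes R$ is semi-prime, while for $0<\mu<1$
\[
P\otimes R_\mu\ \text{ is semi-prime}\quad\Longleftrightarrow\quad\mu\notin\Sigma_c
\]
(Theorem \ref{thm:powers}). In particular $c$ is an isomorphism invariant of $P$. It also follows that the class of factors of the form (full)$\,\otimes\,$(amenable) is not closed under passing to tensor factors.

The union of the sets $\Sigma_c$ is the dense set of all $\lambda\in(0,1)$ with $(\log\lambda)^2/\pi^2\in\mathbb{Q}$. For each such $\lambda$ we show that a tensor product of two full prime III$_\lambda$ factors can also be a tensor product of any larger number of them (Corollary \ref{cor:lengths}). We do not settle either problem for full II$_1$ factors, or for full III$_\lambda$ factors with other values of $\lambda$.

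The idea is that the local algebra of a holomorphic conformal net of central charge $c$ behaves like a tensor product of its two ends: one end can be exchanged between two copies of the algebra. However, the modular flow of a single end rescales a weight, at the rate $\kappa=\pm\pi c/12$, and this never happens for a true tensor factor. We attach a free group to each end to obtain $P$. An amenable factor whose modular group has period $t$ can then compensate for the rescaling only if $\kappa t^2\in2\pi\Z$.

The exchange automorphisms are the twisted sectors of Longo and Xu \cite{LX} and M\"uger \cite{Mu}. The number $\kappa$ is a relative of the modular commutator of \cite{KSKA}, and the principle that a chiral central charge obstructs tensor factorization appears in the physics literature \cite{HOW}. Quadratic obstructions to periodicity of modular flows were found by Marrakchi \cite{Ma}. The study of tensor factors through their flips is due to \cite{IM}.

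All von Neumann algebras have separable predual, and $\otimes$ is the von Neumann tensor product. We write $\alpha\equiv\beta$ if two isomorphisms differ by an inner automorphism, and we set $t_\mu=2\pi/|\log\mu|$. For modular theory and Connes' invariant $T(M)$ we refer to \cite{C73,Ta}.

\section{The ends of an interval rescale a weight.}

Fix $c\in8\mathbb{N}$. Let $\cA$ be the tensor product of $c/8$ copies of the conformal net of the $E_8$ lattice, with vacuum vector $\Omega$. This net has central charge $c$, is completely rational, and has no nontrivial sectors \cite{DX,KLM}. Identify the circle minus a point with $\R$, and put $I=(0,5)$ and $I_j=(j-1,j)$. We first recall what is known about $\cA$. For (1)--(3) see \cite{GF,FH,TL,KLM}; part (4) is the holomorphic case of \cite{Mu}, applied to the action of $S_n$ on $\cA^{\otimes n}$.

\begin{thm}\label{thm:net}
\begin{enumerate}
\item $\cA(I)$ is an amenable factor of type $\III_1$, generated by $\cA(I_1),\dots,\cA(I_5)$.
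\item To each smooth real vector field $f$ on the circle corresponds a self-adjoint operator $K(f)$ such that $e^{itK(f)}$ implements the flow of $f$. A diffeomorphism that is the identity on an interval $J$ acts trivially on $\cA(J)$, and one that is the identity outside $J$ is implemented in $\cA(J)$. There is a dense invariant Fr\'echet space of smooth vectors, containing $\Omega$, on which $K(f)$ is linear in $f$ and $(t,\eta)\mapsto e^{itK(f)}\eta$ is smooth. We have $\langle K(f)\Omega,\Omega\rangle=0$ and, for $f,h\in C_c^\infty(\R)$,
\[
i\langle[K(f),K(h)]\Omega,\Omega\rangle=\pm\frac{c}{24\pi}\int f'''h\,dx .
\]
\item The modular group of the vacuum state on $\cA(I)$ is $\Ad e^{itK(\xi)}$, where $\xi$ is a quadratic polynomial vanishing at $0$ and $5$, with $|\xi'(5)|=2\pi$.
\item Let $g\in S_n$ and let $J$ be a bounded interval. There is a transportable automorphism of $\bigcup_{J'}\cA(J')^{\otimes n}$ that is the identity to the left of $J$, is the permutation $g$ to the right of $J$, and preserves $\cA(J)^{\otimes n}$. It is unique up to $\Ad u$ with $u\in\cA(J)^{\otimes n}$.
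\end{enumerate}
\end{thm}

Here \emph{transportable} means that $J$ can be moved to any other interval by an inner perturbation. This property is preserved by composition, by tensor products, and by conjugation with permutations.

\begin{lem}\label{lem:kappa}
There are commuting flows $\alpha^-,\alpha^+$ on $\cA(I)$, a faithful normal semifinite weight $\psi$, and a real number $\kappa$ with $|\kappa|=\pi c/12$, such that
\begin{equation}\label{eq:scale}
\sigma^\psi_t=\alpha^-_t\alpha^+_t,\qquad\psi\circ\alpha^\pm_{-t}=e^{\pm\kappa t}\psi .
\end{equation}
The flow $\alpha^-$ preserves $\cA(I_1)$ and fixes the other $\cA(I_j)$ pointwise. The same holds for $\alpha^+$ and $\cA(I_5)$.
\end{lem}

\begin{proof}
Choose $f_-\in C_c^\infty(-1,1)$ equal to $\xi$ near $0$, and $f_+\in C_c^\infty(4,6)$ equal to $\xi$ near $5$. Let $\alpha^\pm_t=\Ad e^{itK(f_\pm)}$. These flows commute and have the stated localization.

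Let $h\in C_c^\infty(I)$ be the restriction of $\xi-f_--f_+$ to $I$, and let $\omega$ be the vacuum state. By Theorem \ref{thm:net}(2), the unitaries
\[
w_t=e^{itK(\xi-h)}e^{-itK(\xi)}
\]
belong to $\cA(I)$, and they form a $\sigma^\omega$-cocycle. Hence $w_t=[D\psi:D\omega]_t$ for a weight $\psi$. Since $\xi-h=f_-+f_+$ on $I$, we have $\sigma_t^\psi=\alpha_t^-\alpha_t^+$.

As $\alpha^+_r$ commutes with $\sigma^\psi$, we have $\psi\circ\alpha^+_{-r}=e^{\ell(r)}\psi$ for an additive function $\ell$. Put $\omega_r=\omega\circ\alpha^+_{-r}$ and $U_r=e^{irK(f_+)}$. The chain rule gives
\[
F(t):=\omega([D\omega_r:D\omega]_t)=e^{it\ell(r)}\langle U_rw_t^*U_r^*w_t\Omega,\Omega\rangle .
\]
So $F$ is smooth and $-iF'(0)=\ell(r)+m(r)$, where $m(r)=\langle U_rK(h)U_r^*\Omega,\Omega\rangle$. On the other hand, $F$ is the Fourier transform of the distribution $\nu$ of $\log\Delta_{\omega_r,\omega}$ in the vector $\Omega$, and $\int e^x\,d\nu=\omega_r(1)=1$. By Jensen's inequality,
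\[
\ell(r)+m(r)\le0\qquad(r\in\R).
\]
Thus $\ell$ is locally bounded above, and so $\ell(r)=\kappa r$ for some $\kappa$. Since $m(0)=0$, the inequality forces
\[
\kappa=-m'(0)=-i\langle[K(f_+),K(h)]\Omega,\Omega\rangle .
\]
On $[4,5]$ we have $f_+'''=-h'''$, while $h=\xi$ near $4$ and $h=0$ near $5$. The function $\xi\xi''-\frac12\xi'^2$ is constant. Therefore
\[
\int f_+'''h\,dx=-\Bigl[hh''-\tfrac12h'^2\Bigr]_4^5=-\tfrac12\xi'(5)^2=-2\pi^2,
\]
and $|\kappa|=\pi c/12$. The formula for $\alpha^-$ follows because $\sigma^\psi$ preserves $\psi$.
\end{proof}

The value of $\kappa$ explains the set $\Sigma_c$:
\begin{equation}\label{eq:quant}
\mu\in\Sigma_c\quad\Longleftrightarrow\quad\kappa t_\mu^2\in2\pi\Z .
\end{equation}

We next make the ends periodic. Let $R_\infty$ be an amenable $\III_1$ factor with a faithful normal state $\rho$. On $R_\infty\otimes\cA(I)\otimes R_\infty$, let $\alpha^-$ act also by $\sigma^\rho$ on the first copy of $R_\infty$, and let $\alpha^+$ act also by $\sigma^\rho$ on the second. Then $\alpha^-_r\alpha^+_t$ is outer for $(r,t)\ne(0,0)$. For discrete subgroups $\Lambda_\pm\subset\R$, the crossed product
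\[
N(\Lambda_-,\Lambda_+)=\bigl(R_\infty\otimes\cA(I)\otimes R_\infty\bigr)\rtimes(\Lambda_-\times\Lambda_+)
\]
is therefore an amenable type III factor. Denote its canonical unitaries by $z^\pm_r$, and denote the dual weight of $\rho\otimes\psi\otimes\rho$ again by $\psi$. Extend the flows by
\[
\alpha^\pm_t(z^\pm_r)=e^{\mp i\kappa rt}z^\pm_r,\qquad\alpha^\pm_t(z^\mp_r)=z^\mp_r .
\]
They still commute and satisfy \eqref{eq:scale}. By \eqref{eq:quant},
\begin{equation}\label{eq:period}
\sigma^\psi_{t_\mu}=\Ad(z^-_{t_\mu}z^+_{t_\mu})\quad\text{on }N(t_\mu\Z,t_\mu\Z),\qquad\text{if }\mu\in\Sigma_c .
\end{equation}

The algebra $N(\Lambda_-,\Lambda_+)$ is generated by five \emph{pieces}. Pieces $2,3,4$ are $\cA(I_2),\cA(I_3),\cA(I_4)$. Piece $1$ is generated by $\cA(I_1)$, the first $R_\infty$ and the $z^-_r$. Piece $5$ is generated by $\cA(I_5)$, the second $R_\infty$ and the $z^+_r$. By piece $j$ of a tensor product of such algebras we mean the tensor product of their $j$-th pieces.

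Let $(N^e)_{e\in E}$ and $(N^{e'})_{e'\in E'}$ be finite families of these algebras. Let $\pi_\pm:E\to E'$ be bijections, where $\pi_-$ preserves the groups $\Lambda_-$ and $\pi_+$ preserves the groups $\Lambda_+$. Let $J\subset(1,4)$ be an interval. Take the automorphism of Theorem \ref{thm:net}(4) for $g=\pi_-^{-1}\pi_+$, and follow it by the relabeling $\pi_-$. Relabel the left and right copies of $R_\infty$ by $\pi_-$ and $\pi_+$. The resulting map intertwines the actions of the groups $\Lambda_\pm$, so it extends to an isomorphism
\[
\bigotimes_{e\in E}N^e\longrightarrow\bigotimes_{e'\in E'}N^{e'} .
\]
We call it a \emph{twist of type $(\pi_-,\pi_+)$ in $J$}. A twist in $I_j$ maps each piece onto the piece with the same number. It is the relabeling $\pi_-$ on the pieces before the $j$-th, and the relabeling $\pi_+$ on those after it. Twists in $J$ compose by composing their types. Two twists of the same type in $J$ differ by $\Ad u$ with $u\in\cA(J)^{\otimes E'}$.

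\section{$M(X)$ is a full factor of type III$_\lambda$.}

Fix $\lambda\in\Sigma_c$ and put $N=N(t_\lambda\Z,t_\lambda\Z)$. By \eqref{eq:period} and \cite[Section 1.3]{C73}, there is a faithful normal state $\phi$ on $N$ with $\sigma^\phi_{t_\lambda}=\id$.

By a \emph{graph} $X=(V,E)$ we mean a finite directed graph, with loops and multiple edges allowed, whose vertices are declared \emph{heavy} or \emph{light}. Each vertex carries a discrete subgroup $\Lambda_v\subset\R$, equal to $t_\lambda\Z$ if $v$ is heavy. We call $X$ heavy if all its vertices are. An edge $e$ goes from $e^-$ to $e^+$, and the half-edge $(e,\pm)$ sits at $e^\pm$. Let $q(v)$ be the indegree of $v$ minus its outdegree, and put $q(S)=\sum_{v\in S}q(v)$ for $S\subset V$.

To an edge $e$ attach $N^e=N(\Lambda_{e^-},\Lambda_{e^+})$. To a heavy vertex $v$ attach a copy $F_v$ of $\mathbb{F}_2$ and the algebra
\[
B_v=\bigotimes_{F_v}\Bigl(R_\lambda\otimes\bigotimes_{h\text{ at }v}N\Bigr).
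\]
The infinite tensor product is taken with respect to $\phi$ and the Powers state. Let $N^h\subset B_v$ be the copy of $N$ indexed by $1\in F_v$ and the half-edge $h$. The algebra
\[
B=\bigotimes_eN^e\otimes\bigotimes_{v\text{ heavy}}B_v
\]
is an amenable factor.

For a half-edge $h=(e,\pm)$ at a heavy vertex, define an automorphism $\tau_h$ of $N^e\otimes N^h$ as follows. If the sign is $+$, it is a twist of type $(\id,(12))$ in $I_4$. If the sign is $-$, it is a twist of type $((12),\id)$ in $I_2$. For all half-edges of a given sign we use the same underlying automorphism of $\cA(I)^{\otimes2}$.

Let $\Gamma_v$ be the free product of $F_v$ and the free group on the half-edges at $v$. It acts on $B$: the group $F_v$ shifts $B_v$, and the generator $h$ acts by $\tau_h$. The automorphisms $\tau_{(e,-)}$ and $\tau_{(e,+)}$ commute, because both preserve the pieces and on each piece one of them is trivial. So we obtain an action $\beta$ of $G=\prod_{v\text{ heavy}}\Gamma_v$. We set
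\[
M(X)=B\rtimes G,
\]
with canonical unitaries $u_g$. Clearly $M(X\sqcup X')=M(X)\otimes M(X')$.

A \emph{rewiring} $X\to X'$ consists of a bijection $v\mapsto v'$ of the vertices, preserving their kinds and their groups, and two bijections $\pi_\pm:E\to E'$ with $(\pi_\pm e)^\pm=(e^\pm)'$. It identifies the half-edges by $(e,\pm)\mapsto(\pi_\pm e,\pm)$.

\begin{lem}\label{lem:rewire}
A rewiring induces an isomorphism $M(X)\to M(X')$. This isomorphism is well defined, and compatible with composition, up to inner automorphisms.
\end{lem}

\begin{proof}
Relabel the algebras $B_v$, and apply to $\bigotimes N^e$ a twist of type $(\pi_-,\pi_+)$ in $I_3$. If $h=(e,+)$, then $\tau_h$ is trivial on pieces $1,2,3$, while our map is a relabeling on pieces $4,5$. So our map carries $\tau_h$ to the corresponding automorphism for $X'$. The case $h=(e,-)$ is symmetric. The map is thus equivariant and extends to the crossed products. Another choice of twist changes it by a unitary in piece $3$ of $\bigotimes N^{e'}$, and such a unitary is fixed by the group.
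\end{proof}

For the rest of this section $X$ is heavy and $M=M(X)$. A function $V\to S_n$ defines a rewiring of the disjoint union of $n$ copies of $X$: the copies of $v$, and of the half-edges at $v$, are permuted by the value at $v$. This gives a homomorphism
\begin{equation}\label{eq:hom}
S_n^V\longrightarrow\operatorname{Out}(M^{\otimes n}),
\end{equation}
under which the constant functions give the usual permutations. For $S\subset V$, let $\fl_S\in\Aut(M\otimes M)$ be the automorphism obtained from the function equal to $(12)$ on $S$ and to $1$ elsewhere. We write $\fl_v=\fl_{\{v\}}$, and $\fl_S^{ij}$ when it acts on legs $i,j$ of a longer tensor product.

\begin{lem}\label{lem:flows}
There are a faithful normal semifinite weight $\Psi$ on $M$ and commuting automorphisms $\alpha^v_t$ $(v\in V,\ t\in\R)$ with
\[
\prod_v\alpha^v_t=\sigma^\Psi_t,\qquad\Psi\circ(\alpha^v_t)^{-1}=e^{\kappa q(v)t}\Psi .
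\]
Conjugation by $\fl_S$ sends $\alpha^v_t\otimes\id$ to $\id\otimes\alpha^v_t$ if $v\in S$, and fixes it if $v\notin S$.
\end{lem}

\begin{proof}
Let $\Psi_v$ be the weight on $B_v$ obtained from the product state by replacing $\phi$ with $\psi$ on each $N^h$. Let $\Psi_0=\psi^{\otimes E}\otimes\bigotimes_v\Psi_v$, and let $\Psi$ be its dual weight on $M$. On $B$, let $\alpha^v_t$ act by $\sigma_t^{\Psi_v}$ on $B_v$ and by $\alpha^\pm_t$ on $N^e$ for each half-edge $(e,\pm)$ at $v$. These automorphisms commute, their product is $\sigma_t^{\Psi_0}$, and by \eqref{eq:scale} they scale $\Psi_0$ as stated.

Each $\alpha^v_t$ commutes with every $\tau_h$. Indeed, both are trivial or one is trivial on each piece of $N^e\otimes N^h$, except possibly on an end piece, where $\tau_h$ is the flip and $\alpha_t^v$ acts in the same way on the two copies. Hence $\tau_h$ scales $\Psi_0$. Its square is implemented by a unitary in piece $2$ or $4$, which lies in the centralizer. So $\tau_h$ preserves $\Psi_0$, and $\sigma^\Psi$ fixes $u_h$.

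For $g\in F_v$ we have $\sigma^\Psi_t(u_g)=u_gb_{g,t}$, where $b_{g,t}=[D(\Psi_v\circ\beta_g):D\Psi_v]_t\in B_v$. These unitaries satisfy $\alpha_t^v\beta_g(\alpha^v_t)^{-1}=\beta_g\circ\Ad b_{g,t}$, and they are fixed by $\Gamma_w$ for $w\neq v$. Since $\Gamma_v$ is a free product, $\alpha^v_t$ extends to $M$ by sending $u_g$ to $u_gb_{g,t}$ for $g\in F_v$ and fixing all the other generators of $G$. The extensions commute with each other and with the expectation onto $B$, and their product is $\sigma^\Psi_t$.

Finally, a rewiring is a relabeling on the $B_v$, on the group, and on pieces $1$ and $5$, and the $\alpha^v_t$ are trivial on pieces $2,3,4$ of the $N^e$. This gives the last assertion.
\end{proof}

\begin{prop}\label{prop:full}
If $X$ is heavy and nonempty, then $M$ is a full factor of type $\III_\lambda$.
\end{prop}

\begin{proof}
Denote by $\phi$ also the product state on $B$ and its canonical extension to $M$. Put $\mathbf{N}=\bigotimes_eN^e$.

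The unitaries $u_g$, $g\in F_v$, centralize $\phi$. They act by conjugation on $L^2(M)=\ell^2(G)\otimes L^2(B)$ through the tensor product of the conjugation representation and the Koopman representation. The stabilizers in $F_v$ of nontrivial elements of $\Gamma_v$ are cyclic, and $L^2(B_v)\ominus\mathbb{C}$ is a multiple of the regular representation. So, off the fixed vectors, this representation is weakly contained in the regular one and has spectral gap. The projections onto the fixed vectors of the various $F_v$ commute, and their product is the projection onto $L^2(\mathbf{N})$.

Let $(x_n)$ be a bounded centralizing sequence in $M$. By the previous paragraph, $x_n-E_{\mathbf{N}}(x_n)\to0$ $*$-strongly, so we may assume $x_n\in\mathbf{N}$. Let $\tau=\prod_h\tau_h$. Since $\tau$ is inner in $M$, we have $\tau(x_n)-x_n\to0$ $*$-strongly.

On $N^e\otimes N^{(e,-)}\otimes N^{(e,+)}$, the automorphism $\tau$ is a twist of type $((12),(13))$. Let $\theta$ be a twist of type $(\id,(23))$ acting only on the last two legs. Then $\theta\circ(12)\circ\theta$ also has type $((12),(13))$, and it maps the first leg into the last two. Therefore $\tau\equiv\tau'$ in $\Aut(B)$ for some $\tau'$ with $\tau'(\mathbf{N})\subset\bigotimes_vB_v$. The sequence $\tau'(x_n)$ is centralizing in $B$, so $\tau'(x_n)-x_n\to0$ $*$-strongly. Applying $E_{\mathbf{N}}$ shows that $x_n$ is asymptotically scalar. Hence $M$ is a full factor. It is of type III because it contains $B$ with expectation.

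By \eqref{eq:period}, the cocycle $[D\phi:D\psi]_{t_\lambda}$ in $N$ is a scalar multiple of $(z^-_{t_\lambda}z^+_{t_\lambda})^*$. The tensor square of this unitary is fixed by $\tau_h$, and so is $\psi\otimes\psi$. By the chain rule $[D(\phi\circ\tau_h):D\phi]_{t_\lambda}=1$. It follows that $\sigma^\phi_{t_\lambda}=\id$ on $M$.

Conversely, suppose $\sigma^\phi_t=\Ad u$. Then $u$ commutes with all the $F_v$, so $u\in\mathbf{N}$. Thus $\sigma_t^\phi$ is trivial on the copies of $R_\lambda$, and $t\in t_\lambda\Z$. So $T(M)=t_\lambda\Z$. A full factor is not of type $\III_0$ \cite{C74}, so $M$ is of type $\III_\lambda$.
\end{proof}

\section{The flips of $M(X)\otimes Q$ come from sets of vertices.}

If $\cM=C\otimes D$, let $\fl_C\in\Aut(\cM\otimes\cM)$ exchange the two copies of $C$ and fix both copies of $D$. For $Y\subset\cM$ put
\[
\cH_Y=L^2(\cM)\otimes_YL^2(\cM)=L^2\langle\cM,Y\rangle .
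\]
For $\gamma\in\Aut(\cM)$, let $L^2(\gamma)$ be $L^2(\cM)$ with its left action twisted by $\gamma$. Weak containment of bimodules is written $\prec$.

Recall that weak containment is preserved by restriction, conjugation and Connes fusion. It is also preserved by external tensor products. Indeed, by convexity one can approximate coefficients so that their left and right marginals converge in norm, and then convergence extends from the algebraic to the von Neumann tensor product. By minimality of the spatial norm, every nonzero bimodule over a factor weakly contains the coarse bimodule. A factor is amenable if and only if its trivial bimodule is weakly contained in the coarse one \cite{C76}. So every nonzero bimodule over an amenable factor weakly contains the trivial one.

We also use the following results.

\begin{thm}[{\cite[Proposition 3.2]{BMO}, \cite[Sections 2 and 3]{IM}}]\label{thm:cited}
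\begin{enumerate}
\item If $F$ is a full factor, every bimodule weakly equivalent to $L^2(F)$ contains $L^2(F)$.
\item If there is a normal conditional expectation from $\cM$ onto $C$, then $L^2(C)\subset L^2(\cM)$ as $C$-bimodules.
\item Let $C,C'$ be tensor factors of a factor $\cM$. If $L^2(C)\subset\cH_{C'}$, then $C$ is stably unitarily conjugate to a tensor factor of $C'$. If $\fl_C\equiv\fl_{C'}$, then $C$ and $C'$ are stably unitarily conjugate.
\end{enumerate}
\end{thm}

Let $F$ be a tensor factor of a factor $\cM$. We say that $\gamma\in\Aut(\cM)$ is \emph{inner on $F$} if there is a nonzero $x\in\cM$ with $\gamma(a)x=xa$ for all $a\in F$. Taking slices shows that this notion does not change when $\cM$ is tensored with another factor. If $F'\cap\cM$ is infinite, then polar decomposition and comparison of projections in $F'\cap\cM$ and $\gamma(F)'\cap\cM$ allow us to take $x$ unitary. In particular, the automorphisms that are inner on $F$ form a group.

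\begin{lem}\label{lem:inner}
\begin{enumerate}
\item If $\cM=F_1\otimes F_2\otimes F_3$ and $\gamma$ is inner on $F_1$ and on $F_2$, then it is inner on $F_1\otimes F_2$.
\item If $F$ is a full tensor factor and $L^2(F)\prec L^2(\gamma)$ as $F$-bimodules, then $\gamma$ is inner on $F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After tensoring with $B(\ell^2)$ and perturbing, we may assume $\gamma=\id_{F_1}\otimes\gamma'$. A nonzero slice along $F_1$ of an intertwiner for $F_2$ is then an intertwiner for $F_1\otimes F_2$.

(2) Write $\cM=F\otimes F^c$, and regard $\cH=L^2(\gamma)$ as an $F$-bimodule. The $\cM$-bimodule $\cH_F=L^2(F)\otimes L^2(F^c)\otimes L^2(F^c)$ is weakly contained in $L^2(\cM)$. Restricting both to $\gamma(F)$ gives $\cH\otimes_F\overline{\cH}\prec L^2(F)$. Since $L^2(F)\prec\overline{\cH}$, we get
\[
\cH\prec\cH\otimes_F\overline{\cH}\prec L^2(F).
\]
By Theorem \ref{thm:cited}(1) there is an $F$-bimodular isometry $W:L^2(F)\to\cH$.

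For $y\in F^c$, the compression by $W$ of right multiplication by $y$ commutes with both actions of $F$. It is therefore a scalar, of the form $\langle\eta y,\eta\rangle$ for a fixed $\eta\in L^2(F^c)$. The formula $x(\zeta\otimes\eta y)=W(\zeta)y$ defines a nonzero partial isometry that commutes with the right action of $\cM$. So $x\in\cM$, and $\gamma(a)x=xa$ for $a\in F$.
\end{proof}

The next proposition is a form of Ozawa's relative solidity \cite{Oz}. We prove it by deformation, as in \cite{Po}, in a way that needs no trace.

\begin{prop}\label{prop:dichotomy}
Let $\Gamma$ be a finitely generated free group, and let $\cM=Y\rtimes\Gamma$ be a factor with $\cM=C\otimes D$. Then $L^2(C)\prec\cH_Y$ as $C$-bimodules, or $L^2(D)\prec\cH_Y$ as $D$-bimodules.
\end{prop}

\begin{proof}
Fix a faithful normal state $\varphi=\varphi_C\otimes\varphi_D$. We first find a sequence $(c_i)$ generating $C$ with
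\[
\sum c_i^*c_i=1,\qquad\sum c_i\varphi_Cc_i^*=\varphi_C .
\]
Choose generators $a_0=2^{-1/2},a_1,a_2,\dots$ of $C$ with $\sum a_i^*a_i=1$, and put $\varphi'=\sum a_i\varphi_Ca_i^*$. Since $a_j\varphi_Ca_j^*\le\varphi'$, there are $b_j\in C$ with $\varphi_C^{1/2}a_j^*=b_j\varphi'^{1/2}$. Then $\sum b_j^*b_j=1$ and $\sum b_j\varphi'b_j^*=\varphi_C$. The products $b_ja_i$ have the two required properties. They generate $C$ because $b_j=\sqrt2\,b_ja_0$ and $a_i=\sum_jb_j^*(b_ja_i)$.

On $B(L^2(\cM))$ define
\[
\Phi(x)=\sum c_i^*xc_i,\qquad\Phi_n=\frac1n\sum_{k<n}\Phi^k,\qquad\omega_n(x)=\langle\Phi_n(x)\varphi^{1/2},\varphi^{1/2}\rangle .
\]
Let $p_g\in\langle\cM,Y\rangle$ be the projection onto $u_gL^2(Y)$.

Assume first that $\omega_n(p_g)\not\to0$ for some $g$. Then $\Phi_n(p_g)$ has a nonzero weak limit point $a\in\langle\cM,Y\rangle$, with $0\le a\le1$ and $\Phi(a)=a$. Let $\mathcal{T}$ be the canonical operator-valued weight from $\langle\cM,Y\rangle$ to $\cM$, and let $\hat\varphi=\varphi\circ\mathcal{T}$. We have $\hat\varphi\circ\Phi=\hat\varphi$ and $\hat\varphi(p_g)=1$, so $\hat\varphi(a^2)\le\hat\varphi(a)\le1$. Now
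\[
\sum_i[a,c_i]^*[a,c_i]=\Phi(a^2)-a^2
\]
has weight zero. Hence $a$ commutes with $C$. The element $(\id\otimes\varphi_D)\mathcal{T}(a^2)$ is invariant under the unitaries of $C$, so it is the scalar $\hat\varphi(a^2)$. Thus
\[
x\mapsto\hat\varphi(a^2)^{-1}(\id\otimes\varphi_D)\mathcal{T}(axa)
\]
is a normal conditional expectation of $\langle\cM,Y\rangle$ onto $C$. By Theorem \ref{thm:cited}(2), $L^2(C)\subset\cH_Y$.

Assume now that $\omega_n(p_g)\to0$ for all $g$. Attach to the edges of the Cayley tree of $\Gamma$ independent random variables, uniformly distributed on $[-\pi,\pi]$. Let $L$ be the abelian algebra they generate, and put $\tilde\cM=(Y\otimes L)\rtimes\Gamma$. For a free generator $s$, let $x_s$ be the variable on the edge from $1$ to $s$. Define $\delta_r\in\Aut(\tilde\cM)$ to be the identity on $Y\otimes L$ and to send $u_s$ to $e^{irx_s}u_s$.

Let $U_r$ be the canonical implementation of $\delta_r$, and let $e$ be the projection onto $L^2(\cM)$. Then
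\[
eU_re=\sum_g\Bigl(\frac{\sin\pi r}{\pi r}\Bigr)^{|g|}p_g .
\]
Regard $\omega_n$ as a state on $B(L^2(\tilde\cM))$. By our assumption, $\omega_n(U_r^*eU_r)\to0$ for each $r\neq0$.

The Koopman representation on $L^2(L)\ominus\mathbb{C}$ is a multiple of the regular one. So $L^2(\tilde\cM)\ominus L^2(\cM)$ is a multiple of $\cH_Y$, and
\[
f_{n,r}(x,y)=\omega_n\bigl(U_r^*(1-e)\,xJy^*J\,(1-e)U_r\bigr),\qquad x,y\in D,
\]
is a sum of coefficients of $\cH_Y$. As $n\to\infty$, its difference with $\omega_n(\delta_{-r}(x)J\delta_{-r}(y)^*J)$ tends to $0$.

The restrictions of $\omega_n$ to $\tilde\cM$ and to $J\tilde\cM J$ are normal and do not depend on $n$. So, by the Cauchy--Schwarz inequality, the last expression converges as $r\to0$, uniformly in $n$, to
\[
\omega_n(xJy^*J)=\langle x\varphi^{1/2}y,\varphi^{1/2}\rangle .
\]
This is the coefficient of a cyclic vector of $L^2(D)$. Hence $L^2(D)\prec\cH_Y$.
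\end{proof}

Now let $M=M(X)$ with $X$ heavy and nonempty. For $v\in V$ put $Y_v=B\rtimes\prod_{w\ne v}\Gamma_w$, so that $M=Y_v\rtimes\Gamma_v$. Let $\cK_v$ be the restriction of $L^2(\fl_v)$ to $M=M\otimes1$.

\begin{lem}\label{lem:K}
$\cH_{Y_v}\prec\cK_v$ as $M$-bimodules.
\end{lem}

\begin{proof}
Consider the $(M\otimes M)$-bimodule $\cH_{M\otimes1}$, and make it an $M$-bimodule through $x\mapsto\fl_v(x\otimes1)$. It is then $L^2(M^{\otimes3})$, with the first leg acting on the left through $\fl_v^{12}$ and on the right through $\fl_v^{13}$. By \eqref{eq:hom} we have $(\fl_v^{13})^{-1}\fl_v^{12}\equiv\fl_v^{12}\fl_v^{23}$, and $\fl_v^{23}$ fixes the first leg. So this bimodule is a multiple of $\cK_v$.

Since $B$ is amenable, $\cH_{M\otimes B}\prec\cH_{M\otimes1}$. The automorphism $\fl_v$ preserves $B\otimes B$ and exchanges the two copies of $\Gamma_v$, so
\[
\fl_v^{-1}(M\otimes B)=Y_v\otimes(B\rtimes\Gamma_v).
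\]
Hence $\cH_{M\otimes B}$, made an $M$-bimodule in the same way, is a multiple of $\cH_{Y_v}$.
\end{proof}

\begin{thm}\label{thm:flips}
Let $Q$ be an infinite amenable factor, and suppose that $M\otimes Q=C\otimes D$. Then there are $S\subset V$ and $\theta\in\Aut(Q\otimes Q)$ with $\fl_C\equiv\fl_S\otimes\theta$.
\end{thm}

\begin{proof}
Put $\cM=M\otimes Q=(Y_v\otimes Q)\rtimes\Gamma_v$, and extend each $\fl_S$ by the identity on $Q\otimes Q$. Let $S$ be the set of vertices $v$ with $L^2(D)\prec\cK_v\otimes L^2(Q)$ as $D$-bimodules. By Proposition \ref{prop:dichotomy} and Lemma \ref{lem:K}, every $v\notin S$ satisfies $L^2(C)\prec\cK_v\otimes L^2(Q)$ as $C$-bimodules.

We work in $\cM^{\otimes3}$, with subscripts indicating legs. The algebras
\[
F=\fl_C^{12}(M_1)\subset D_1\otimes C_2,\qquad\tilde F=\fl_C^{12}(M_2)\subset C_1\otimes D_2
\]
are full tensor factors. Put $\gamma=\fl_C^{13}\fl_S^{13}$.

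Let $v\in S$. As a bimodule over $\cM_1\otimes\cM_2$, $L^2(\fl_v^{13})$ is a multiple of $(\cK_v\otimes L^2(Q))\otimes L^2(\cM)$. So it weakly contains the trivial bimodule of $D_1\otimes C_2$, and hence that of $F$. By Lemma \ref{lem:inner}(2), $\fl_v^{13}$ is inner on $F$. Since $\fl_C^{13}$ fixes $F$ pointwise, $\gamma$ is inner on $F$.

In the same way, $\fl_{V\setminus S}^{13}$ is inner on $\tilde F$, and $\fl_D^{13}$ fixes $\tilde F$ pointwise. As $Q$ is amenable, $L^2(\fl_Q^{13})$ weakly contains the trivial bimodule, so $\fl_Q^{13}$ is also inner on $\tilde F$. Since
\[
\fl_C\fl_S\equiv\fl_D\fl_Q\fl_{V\setminus S},
\]
$\gamma$ is inner on $\tilde F$.

By Lemma \ref{lem:inner}(1), after an inner perturbation $\gamma$ is the identity on $F\otimes\tilde F$. The relative commutant of $F\otimes\tilde F$ in $\cM_1\otimes\cM_2$ is the amenable factor $\fl_C^{12}(Q_1\otimes Q_2)$. Therefore $L^2(\gamma)$ weakly contains the trivial bimodule of $\cM_1\otimes\cM_2$. By Lemma \ref{lem:inner}(2), $\gamma$ is inner on $M_1$.

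Dropping the second leg, we conclude that $\fl_C\fl_S$ is inner on $M\otimes1$. Conjugating by $\fl_\cM$ shows that it is inner on $1\otimes M$, and so it is inner on $M\otimes M$. Because $Q\otimes Q$ is infinite, $\fl_C\fl_S\equiv\id\otimes\theta$ for some $\theta$. As $\fl_S^2\equiv\id$, the theorem follows.
\end{proof}

\section{$P\otimes R_\mu$ splits only for $\mu\in\Sigma_c$.}

We now show that a true tensor factor cannot have the scaling property of Lemma \ref{lem:flows}.

\begin{lem}\label{lem:anomaly}
Let $\cM=C\otimes D$ be a factor with a faithful normal semifinite weight $\Psi$, and let $t\in\R$. Let $\alpha,\alpha'$ be commuting automorphisms with $\alpha\alpha'=\sigma^\Psi_t$ and $\Psi\circ\alpha^{-1}=e^\ell\Psi$. Suppose that some $\Theta\equiv\fl_C$ satisfies
\[
\Theta(\alpha\otimes\id)\Theta^{-1}=\id\otimes\alpha,\qquad\Theta(\alpha'\otimes\id)\Theta^{-1}=\alpha'\otimes\id .
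\]
Then $e^{it\ell}=1$.
\end{lem}

\begin{proof}
Let $\varphi=\varphi_C\otimes\varphi_D$ be a faithful normal state, and put $\gamma=\sigma_t^{\varphi_C}\otimes\id_D$ and $\gamma'=\id_C\otimes\sigma_t^{\varphi_D}$. Then $\alpha\alpha'\equiv\gamma\gamma'$. Tensoring with $\id$ and conjugating by $\Theta$ gives $\alpha'\otimes\alpha\equiv\gamma'\otimes\gamma$. So
\[
\alpha=\Ad a\circ\gamma,\qquad\alpha'=\Ad a'\circ\gamma'
\]
for some unitaries $a,a'$. Since both pairs of automorphisms commute, $a\gamma(a')=k\,a'\gamma'(a)$ for a scalar $k$.

Such a scalar is defined for any two commuting pairs that agree modulo inner automorphisms. It does not change if both pairs are conjugated by the same automorphism. It also does not change if the first pair alone is conjugated by $\Ad w$, since $a$ and $a'$ are then replaced by $wa\gamma(w^*)$ and $wa'\gamma'(w^*)$.

Apply this to $(\alpha\otimes\id,\alpha'\otimes\id)$, conjugated by $\Theta$, and to $(\gamma\otimes\id,\gamma'\otimes\id)$, conjugated by $\fl_C$. We find that $k$ is the scalar attached to $(\id\otimes\alpha,\alpha'\otimes\id)$ and $(\id\otimes\gamma,\gamma'\otimes\id)$. The two members of these pairs act on different legs, so $k=1$.

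The cocycle $v=[D\Psi:D\varphi]_t$ therefore equals $z\,a\gamma(a')=z\,a'\gamma'(a)$ for a scalar $z$. Also $[D(\varphi\circ\alpha^{-1}):D\varphi]_t=a\,\gamma\gamma'(a^*)$. By the chain rule,
\begin{align*}
e^{it\ell}=[D(\Psi\circ\alpha^{-1}):D\Psi]_t&=\alpha(v)\,a\,\gamma\gamma'(a^*)\,v^*\\
&=a\,\gamma(v)\,\gamma\gamma'(a^*)\,v^*=z\,a\gamma(a')\,v^*=1.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:level}
In the situation of Theorem \ref{thm:flips}, $\kappa\,q(S)\,t^2\in2\pi\Z$ for every $t\in T(Q)$. If $S=\emptyset$ then $C$ is amenable, and if $S=V$ then $D$ is amenable.
\end{prop}

\begin{proof}
Choose a faithful normal state $\chi$ on $Q$ with $\sigma_t^\chi=\id$. By Lemma \ref{lem:flows}, we may apply Lemma \ref{lem:anomaly} to the weight $\Psi\otimes\chi$ and to
\[
\alpha=\prod_{v\in S}\alpha_t^v\otimes\id_Q,\qquad\alpha'=\prod_{v\notin S}\alpha_t^v\otimes\id_Q,\qquad\Theta=\fl_S\otimes\theta .
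\]
Here $\ell=\kappa q(S)t$, which gives the first claim.

If $S=\emptyset$, then $\fl_C\equiv\id\otimes\theta$, so $L^2(\fl_C)$ weakly contains the trivial bimodule. Its restriction to $C\otimes1$ is a multiple of the coarse bimodule, so $C$ is amenable. If $S=V$, the same argument applies to $\fl_D=\fl_C\fl_{M\otimes Q}$.
\end{proof}

\begin{thm}\label{thm:powers}
Let $c\in8\mathbb{N}$ and $\lambda\in\Sigma_c$. There is a full prime factor $P$ of type $\III_\lambda$ with the following properties:
\begin{enumerate}
\item $P\otimes R$ is semi-prime;
\item for $0<\mu<1$, the factor $P\otimes R_\mu$ is a tensor product of two nonamenable factors if and only if $\mu\in\Sigma_c$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X$ be a single edge between two distinct heavy vertices, and put $P=M(X)$. By Proposition \ref{prop:full}, $P$ is full and of type $\III_\lambda$.

Suppose $P\otimes Q=C\otimes D$, where $Q$ is infinite and amenable and $C,D$ are nonamenable. By Proposition \ref{prop:level}, the set $S$ is a single vertex. Then $q(S)=\pm1$, and so
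\[
\kappa t^2\in2\pi\Z\qquad\text{for all }t\in T(Q).
\]
This is impossible when $Q$ is semifinite, since then $T(Q)=\R$. Taking $Q=R\otimes B(\ell^2)$ proves (1). Taking $Q=B(\ell^2)$ proves that $P$ is prime, because a full amenable factor is of type I. For $Q=R_\mu$ we have $t_\mu\in T(Q)$, and \eqref{eq:quant} gives $\mu\in\Sigma_c$.

Conversely, let $\mu\in\Sigma_c$. Let $X'$ be a single edge between two distinct light vertices, both carrying the group $t_\mu\Z$. Then $Q_0=M(X')=N(t_\mu\Z,t_\mu\Z)$ is an amenable factor, and $t_\mu\in T(Q_0)$ by \eqref{eq:period}. The amenable factor $Q_0\otimes R_\mu$ has $\mu$ in its $S$ invariant and $t_\mu$ in its $T$ invariant. It is therefore of type $\III_\mu$, and isomorphic to $R_\mu$ \cite{C76}.

Exchange the heads of the two edges of $X\sqcup X'$. This is a rewiring onto a graph $X_1\sqcup X_2$ in which each $X_i$ has one heavy and one light vertex. By Lemma \ref{lem:rewire},
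\[
P\otimes R_\mu\cong P\otimes Q_0\otimes R_\mu\cong M(X_1)\otimes\bigl(M(X_2)\otimes R_\mu\bigr).
\]
Each $M(X_i)$ contains $L(\mathbb{F}_2)$ with expectation, and so is nonamenable.
\end{proof}

\begin{cor}
Let $\mu\in\Sigma_c$ and write $P\otimes R_\mu=C\otimes D$ with $C,D$ nonamenable. Then neither $C$ nor $D$ is a tensor product of a full factor and an amenable factor.
\end{cor}

\begin{proof}
Suppose $C=C_0\otimes C_1$ with $C_0$ full and $C_1$ amenable. Then $C_0$ is diffuse. Since $R_\mu$ is amenable, $\cH_P$ is weakly equivalent to $L^2(P\otimes R_\mu)$, which is a multiple of $L^2(C_0)$. By Theorem \ref{thm:cited}(1) and (3), $C_0$ is stably unitarily conjugate to a tensor factor of $P$, and hence to $P$, as $P$ is prime. Its relative commutant $C_1\otimes D$ is then amenable, which is a contradiction. The argument for $D$ is the same.
\end{proof}

\section{Prime factorization is not unique in type III$_\lambda$.}

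Let $0<\lambda<1$ with $(\log\lambda)^2/\pi^2\in\mathbb{Q}$, and choose $c$ with $\lambda\in\Sigma_c$. Let $\mathbf{q}=(q_1,\dots,q_n)$ be a nonempty sequence of integers with sum zero. There is a heavy graph $X$ whose $i$-th vertex has indegree $\max(q_i,0)$ and outdegree $\max(-q_i,0)$. Any two such graphs differ by a rewiring, so we may write $M(\mathbf{q})=M(X)$. This is a full factor of type $\III_\lambda$, and it does not depend on the order of the $q_i$.

\begin{thm}\label{thm:zero}
We have $M(\mathbf{q})\cong C\otimes D$ with $C,D$ diffuse if and only if $\mathbf{q}$ can be partitioned into nonempty zero-sum subsequences $\mathbf{q}',\mathbf{q}''$ with $C\cong M(\mathbf{q}')$ and $D\cong M(\mathbf{q}'')$. In particular, $M(\mathbf{q})$ is prime exactly when no proper nonempty subsequence of $\mathbf{q}$ has sum zero.
\end{thm}

\begin{proof}
Given a partition into zero-sum subsequences, rewire $X$ onto the disjoint union of graphs for $\mathbf{q}'$ and $\mathbf{q}''$. This gives $M(\mathbf{q})\cong M(\mathbf{q}')\otimes M(\mathbf{q}'')$. Let $S$ be the set of vertices belonging to $\mathbf{q}'$. By Lemma \ref{lem:rewire}, this isomorphism carries $\fl_S$ to $\fl_{M(\mathbf{q}')}$ and $\fl_{V\setminus S}$ to $\fl_{M(\mathbf{q}'')}$, up to inner automorphisms.

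Conversely, let $M(\mathbf{q})=C\otimes D$. Apply Theorem \ref{thm:flips} with $Q=B(\ell^2)$, all of whose automorphisms are inner. We get $\fl_C\equiv\fl_S$ and $\fl_D\equiv\fl_{V\setminus S}$ for some $S\subset V$. Since $T(Q)=\R$, Proposition \ref{prop:level} gives $q(S)=0$. The factors $C$ and $D$ are full and diffuse, hence nonamenable, so $S\neq\emptyset,V$. By the first paragraph and Theorem \ref{thm:cited}(3), $C$ and $D$ are stably isomorphic to $M(\mathbf{q}')$ and $M(\mathbf{q}'')$. These factors are of type III, so stable isomorphism is isomorphism.
\end{proof}

\begin{cor}\label{cor:lengths}
Let $0<\lambda<1$ with $(\log\lambda)^2/\pi^2\in\mathbb{Q}$.
\begin{enumerate}
\item For every $n\ge2$ there are full prime $\III_\lambda$ factors $P_1,P_2,P_3,P_4$ with
\[
P_1\otimes P_2\cong P_3\otimes P_4^{\otimes n}.
\]
\item For every finite nonempty set $L\subset\{2,3,\dots\}$ there is a full $\III_\lambda$ factor that is a tensor product of $k$ prime factors if and only if $k\in L$.
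\end{enumerate}
\end{cor}

\begin{proof}
For (1), take
\begin{gather*}
P_1=M(n,-1,\dots,-1),\qquad P_2=M(-n,1,\dots,1),\\
P_3=M(n,-n),\qquad P_4=M(1,-1).
\end{gather*}
For (2), Theorem \ref{thm:zero} and induction show that the lengths of the prime factorizations of $M(\mathbf{q})$ are the numbers of blocks in the partitions of $\mathbf{q}$ into minimal zero-sum subsequences. The zero-sum sequences of integers form a Krull monoid with class group $\Z$ and a prime divisor in each class. By Kainrath's theorem \cite{Ka}, every finite nonempty subset of $\{2,3,\dots\}$ is a set of lengths in such a monoid.
\end{proof}

\end{document}
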